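\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theor}{Theorem}
\renewcommand{\thetheor}{\Alph{theor}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\sF}{{}^*\!F}
\newcommand{\sC}{{}^*C}
\newcommand{\amap}{\rightsquigarrow}

\begin{document}

\title[Biexact subgroups of $\Out(F_N)$]{Geodesic currents and biexactness of subgroups of $\Out(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F_N$ be a free group of rank $N\ge 2$. We prove that every subgroup $H$ of $\Out(F_N)$, including $\Out(F_N)$ itself, is \emph{biexact} in the sense of Ozawa relative to the centralizers in $H$ of its non-abelian free subgroups. This family of subgroups is the smallest possible.

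As a consequence, we classify the subgroups of $\Out(F_N)$ that are biexact, and those whose von Neumann algebra is solid. In both cases they are exactly the subgroups that do not contain $\Z\times F_2$.
\end{abstract}

\maketitle

\section{Introduction}

Biexactness is one of the main ways in which negative curvature enters the theory of von Neumann algebras. For a countable group $H$, the two-sided action $(s,t)\cdot g=sgt^{-1}$ of $H\times H$ extends to the space $\beta H$ of ultrafilters on $H$. The group $H$ is \emph{biexact} if the action on $\beta H\smallsetminus H$ is topologically amenable. Hyperbolic groups have this property. Ozawa~\cite{Oz1} proved that the von Neumann algebra $\mathcal L(H)$ of a biexact group is \emph{solid}, which means that every diffuse subalgebra has amenable relative commutant.

A group that contains $\Z\times F_2$ is never biexact, and for such groups one uses a relative notion. Given a family $\mathcal G$ of subgroups, call a subset of $H$ \emph{small} if it is covered by a finite set and finitely many sets $sKt$, with $K\in\mathcal G$ and $s,t\in H$. Then $H$ is \emph{biexact relative to $\mathcal G$} if $H\times H$ acts amenably on the compact space of ultrafilters that contain no small set (see \cite[Proposition~15.2.3]{BO}). The family $\mathcal G$ then controls the position of commuting subalgebras in $\mathcal L(H)$. For a given class of groups, the basic problem is to decide which members are biexact and to find the smallest family $\mathcal G$ for the others.

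\smallskip

For relatively hyperbolic groups much is now known. Oyakawa~\cite{Oy} showed that they are biexact when their peripheral subgroups are. Chifan, Toyosawa and Yang~\cite{CTY} proved that finitely generated exact relatively hyperbolic groups are biexact relative to their peripheral subgroups. For subgroups of mapping class groups of closed surfaces, Chifan~\cite{Ch} proved that a diffuse subalgebra with non-amenable relative commutant intertwines into the algebra of a curve stabilizer.

Less is known for $\Out(F_N)$, which is neither relatively hyperbolic nor hierarchically hyperbolic when $N\ge3$. Bestvina, Guirardel and Horbez~\cite{BGH} proved that it is exact, that is, that the \emph{one-sided} action on $\beta\Out(F_N)$ is amenable. Osin, Toyosawa and Yang~\cite{OTY} proved that acylindrically hyperbolic groups are properly proximal, which answered a question from \cite{BIP} about $\Out(F_N)$. Chifan proved that exact acylindrically hyperbolic groups with infinite conjugacy classes have prime von Neumann algebras (see the introduction of \cite{Ch}). For non-amenable groups with infinite conjugacy classes, each of these three properties is a consequence of biexactness. To our knowledge, the basic problem above has remained open for $\Out(F_N)$ and its subgroups.

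\smallskip

We solve this problem here. Both theorems below are special cases of Theorem~\ref{thm:main}, which concerns arbitrary subgroups of $\Out(F_N)\times\Out(F_N)$.

\begin{theor}\label{thm:A}
Let $N\ge2$ and let $H$ be any subgroup of $\Out(F_N)$. Then $H$ is biexact relative to the family
\[
\mathcal G_H=\{C_H(Q): Q\le H \text{ is free of rank two}\}.
\]
Conversely, if $H$ is biexact relative to a family $\mathcal G$, then every member of $\mathcal G_H$ is small with respect to $\mathcal G$.
\end{theor}

\begin{theor}\label{thm:B}
Let $N\ge2$. For a subgroup $H\le\Out(F_N)$ the following are equivalent:
\begin{enumerate}
\item $H$ is biexact.
\item $\mathcal L(H)$ is solid.
\item $H$ contains no subgroup isomorphic to $\Z\times F_2$.
\end{enumerate}
\end{theor}

The subgroup $H$ is not assumed to be finitely generated, undistorted or irreducible. Neither (2) nor (3) implies (1) for general exact groups. Indeed, $SL_3(\Z)$ satisfies (3) and is not biexact~\cite{Sa}, and exact groups satisfying (2) but not (1) are constructed in \cite{Sol}.

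\smallskip

The main new ingredient is Proposition~\ref{prop:currents}, which assigns to every non-zero geodesic current a random conjugacy class, in an asymptotically equivariant way. It is applied as follows. An ultrafilter $\omega$ on $\Out(F_N)$ determines a limiting $\R$-tree. The currents of the long words $g(w)$, as $g\to\omega$, are governed by the length measures on this tree. This yields finitely many projective currents that do not change when $\omega$ is translated on the right. The proposition then lets us replace the group acting on the left by the stabilizer of a conjugacy class. We repeat the argument with currents relative to the classes already fixed. When no relative current is left, the left translations that remain can be converted into right translations, and \cite{BGH} applies.

The reduction to stabilizers is due to Ozawa~\cite{Oz2}, and it also drives the induction in \cite{BGH}. A division into bounded and unbounded relative length occurs in \cite{CTY}, for a different length function. We use bounded cancellation as Kapovich and Lustig~\cite{KL} do in pairing trees with currents: it causes bounded errors at the ends of a subword, and these are negligible when the subword is long.

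\medskip

Section~\ref{sect:app} contains the following applications.
\begin{itemize}
\item A torsion-free countable group with a finitely generated non-abelian free normal subgroup, for example $F_n\rtimes F_m$, is biexact if and only if it does not contain $\Z\times F_2$. This is a non-abelian counterpart of the biexactness of $\Z^2\rtimes SL_2(\Z)$, proved in \cite{Oz3}.
\item For $H\le\Out(F_N)$, every diffuse subalgebra of $\mathcal L(H)$ with non-amenable relative commutant intertwines into the algebra of the centralizer of a non-abelian free subgroup.
\item Among subgroups of the groups $\Out(F_N)$, containing $\Z\times F_2$ is an invariant of measure equivalence.
\end{itemize}

\section{Amenable actions}

Throughout the paper $F=F_N$ and $G=\Out(F)$. We fix a basis $B$ of $F$, with Cayley tree $T_B$. We write $|w|$ for the reduced length of $w$, $\|w\|$ for its cyclically reduced length, and $[w]$ for its conjugacy class. An outer automorphism \emph{acts trivially} on a subgroup if one of its representatives is the identity on that subgroup.

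\begin{defn}[Amenability]
Let a countable group $\Gamma$ act on a measurable space $Y$ and on a countable set $I$. We write $Y\amap I$ if, for every probability measure $m$ on $Y$, every finite $S\subseteq\Gamma$ and every $\epsilon>0$, there is a measurable map $\nu:Y\to\Prob(I)$ such that
\[
\int_Y\|\nu(sy)-s\nu(y)\|_1\,dm(y)<\epsilon\qquad\text{for all }s\in S.
\]
The action on $Y$ is \emph{amenable} if $Y\amap\Gamma$.
\end{defn}

For a continuous action on a compact space, with its Borel structure, this is equivalent to topological amenability \cite[Proposition~5.2.1]{BO}. Call a sequence of measurable maps $\nu_n:Y\to\Prob(I)$ \emph{asymptotically equivariant} if $\|\nu_n(sy)-s\nu_n(y)\|_1\to0$ for all $s$ and $y$. By dominated convergence, such a sequence gives $Y\amap I$.

The next lemma is essentially from \cite{Oz2}.

\begin{lem}\label{lem:reduce}
Let $\Gamma$ act on $Y$ and on $I$ as above.
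\begin{enumerate}
\item Amenability passes to subgroups, to invariant measurable subsets, and to finite unions of such subsets. It can be checked on finitely generated subgroups.
\item If $Y\amap I$ and every stabilizer $\Gamma_i$ acts amenably on $Y$, then so does $\Gamma$. In particular, $\Gamma$ acts amenably if a subgroup of finite index, or a normal subgroup with abelian quotient, does.
\item If $f:Y\to I$ is measurable and equivariant, and each $\Gamma_i$ acts amenably on $f^{-1}(i)$, then $\Gamma$ acts amenably on $Y$.
\end{enumerate}
\end{lem}

\begin{proof}
For a subgroup $\Gamma'$, push measures forward by a $\Gamma'$-equivariant map $\Gamma\to\Gamma'$. The rest of (1) is immediate.

For (2), write each $i\in I$ as $\gamma_i\bar\imath$, where $\bar\imath$ is a base point of its orbit. Given $m,S,\epsilon$, take $\nu$ as in the definition, and a finite set $I_0$ with $\int\nu(y)(I\smallsetminus I_0)\,dm<\epsilon$. Choose maps $\kappa_{\bar\imath}:Y\to\Prob(\Gamma_{\bar\imath})$ such that, for $i\in I_0$ and $s\in S$, the equivariance error of $\kappa_{\bar\imath}$ for the element $\gamma_{si}^{-1}s\gamma_i$ and the measure $\gamma_i^{-1}m$ is less than $\epsilon/|I_0|$. Then the map
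\[
y\longmapsto\sum_{i\in I}\nu(y)(i)\,\gamma_i\,\kappa_{\bar\imath}(\gamma_i^{-1}y)
\]
has error at most $4\epsilon$. For the last assertion of (2), take constant maps given by F{\o}lner sets of the quotient. The same formula with $\nu(y)=\delta_{f(y)}$ proves (3).
\end{proof}

A \emph{McCool group} is the pointwise stabilizer in $G$ of a finite, possibly empty, set of conjugacy classes. We need the following known results.

\begin{prop}\label{prop:known}$ $
\begin{enumerate}
\item {\rm(Bestvina--Guirardel--Horbez~\cite{BGH})} The action of $G$ on $\beta G$ by right translations is amenable.
\item {\rm(Guirardel--Levitt~\cite{GuL})} There is no infinite strictly decreasing sequence of McCool groups in $G$.
\item {\rm(Bestvina--Feighn--Handel~\cite{BFH})} Every non-amenable subgroup of $G$ contains a free group of rank two.
\end{enumerate}
\end{prop}

\begin{defn}\label{defn:X}
For $\Gamma\le G\times G$ and $\omega\in\beta G$ put
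\[
\Gamma_\omega=\{(\varphi,\psi)\in\Gamma:\varphi g\psi^{-1}=g\text{ for $\omega$-almost every }g\},
\]
and let $X_\Gamma$ be the set of all $\omega$ for which $\Gamma_\omega$ is amenable. We say that $\varphi\in G$ is \emph{$\omega$-rigid} if the function $g\mapsto g^{-1}\varphi g$ is $\omega$-almost everywhere constant.
\end{defn}

The set $X_\Gamma$ is $\Gamma$-invariant. It is closed, because non-amenability is witnessed by a finitely generated subgroup. If $\Gamma'\le\Gamma$, then $X_\Gamma\subseteq X_{\Gamma'}$.

\begin{lem}\label{lem:rigid}
Let $Y\subseteq X_\Gamma$ be a $\Gamma$-invariant Borel set. Suppose that $\varphi$ is $\omega$-rigid for all $(\varphi,\psi)\in\Gamma$ and all $\omega\in Y$. Then $\Gamma$ acts amenably on $Y$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is finitely generated. Let $\theta_\omega(\varphi,\psi)$ be the almost sure value of $g^{-1}\varphi g$. Then $\omega\mapsto\theta_\omega$ is a Borel map to the countable set $\mathrm{Hom}(\Gamma,G)$. It is equivariant when $\gamma_0=(\varphi_0,\psi_0)$ acts by $(\gamma_0\theta)(\gamma)=\psi_0\theta(\gamma_0^{-1}\gamma\gamma_0)\psi_0^{-1}$. By Lemma~\ref{lem:reduce}(3), it suffices to consider the action of a stabilizer $\Gamma_\theta$ on a non-empty fiber $Y_\theta$.

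For $\gamma=(\varphi,\psi)\in\Gamma_\theta$, the element $\kappa(\gamma)=\psi\theta(\gamma)^{-1}$ centralizes $\theta(\Gamma)$. It follows that $\kappa:\Gamma_\theta\to G$ is a homomorphism. On $Y_\theta$ the element $\gamma$ acts as right translation by $\kappa(\gamma)^{-1}$. Thus Proposition~\ref{prop:known}(1) gives $Y_\theta\amap G$, where $\Gamma_\theta$ acts on $G$ through $\kappa$. All point stabilizers are equal to $\ker\kappa$. This group lies in $\Gamma_\omega$ for $\omega\in Y_\theta$, so it is amenable, and Lemma~\ref{lem:reduce}(2) applies.
\end{proof}

\section{Ultrapowers and $\R$-trees}

An isometric action on an $\R$-tree is \emph{very small} if arc stabilizers are trivial or maximal cyclic and tripod stabilizers are trivial. Non-trivial limits of rescaled free simplicial actions are very small \cite{Pa,CL}. An \emph{invariant length measure} is an invariant family of finite Borel measures on the segments of the tree that is compatible with restriction.

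\begin{prop}\label{prop:trees}
Let $T$ be an $\R$-tree with a non-trivial minimal very small action of a non-abelian free group of finite rank.
\begin{enumerate}
\item {\rm(\cite{CM})} The action is determined by its translation length function.
\item {\rm(\cite{GaL,Le})} There are finitely many orbits of directions at branch points. Point stabilizers are finitely generated and fall into finitely many conjugacy classes.
\item {\rm(\cite{Le})} The tree $T$ is a finite graph of actions in which every vertex action has dense orbits (a vertex tree may be a point).
\item {\rm(\cite[Section~5]{Gui})} If $T$ has dense orbits, then its non-atomic invariant length measures form a finite-dimensional cone.
\end{enumerate}
\end{prop}

\begin{defn}[Subordinate pseudo-metrics]
Let $(T,d)$ be an $F$-tree as in Proposition~\ref{prop:trees}. A pseudo-metric $d'$ on $T$ is \emph{subordinate} if it is $F$-invariant, additive along segments, and bounded above by a multiple of $d$. Let $\mathcal K(T)\subseteq\R^F$ be the set of translation length functions of subordinate pseudo-metrics.
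\end{defn}

\begin{lem}\label{lem:cone}
The set $\mathcal K(T)$ is a finitely generated convex cone, and the length function of $T$ lies in its relative interior.
\end{lem}

\begin{proof}
A subordinate pseudo-metric is given by a bounded invariant density with respect to Lebesgue measure. On a vertex tree from Proposition~\ref{prop:trees}(3), the bounded invariant measurable functions form a finite-dimensional algebra, by Proposition~\ref{prop:trees}(4). They are therefore the functions that are constant on the pieces of a finite invariant partition. On an edge of the graph of actions, only the total mass affects translation lengths. So $\mathcal K(T)$ is generated by one function for each piece and one for each orbit of edges. The length function of $T$ is the sum of these generators.
\end{proof}

Let $\omega$ be an ultrafilter on a countable set. We denote ultrapowers along $\omega$ by $\sF$, ${}^*\R$, and so on. The elements of $\sF$ of finite length are those of $F$, and every $x\in\sF$ has a limit $\lim x\in F\cup\partial F$. A family of automorphisms of $F$ defines an injective homomorphism $F\to\sF$. We call a finitely generated subgroup of its image \emph{admissible}. Two positive infinite elements of ${}^*\R$ have the \emph{same scale} if their ratio is neither infinite nor infinitesimal.

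The following argument is in the spirit of Morgan and Shalen~\cite{MS}.

\begin{lem}\label{lem:scales}
Let $V\le\sF$ be finitely generated. Then the infinite numbers among $|v|$ and $\|v\|$, for $v\in V$, have only finitely many scales.
\end{lem}

\begin{proof}
Take a Schottky representation $\rho:F\to SL_2(\R)$. The entries of $\rho(V)$ generate a finitely generated subfield of ${}^*\R$. Each of the numbers in question has the scale of $\log t$ for an infinite element $t$ of this field. Namely, take for $t$ the sum of the squares of the entries of $\rho(v)$, or the square of its trace. If $\log t_1,\dots,\log t_m$ have distinct scales, then distinct monomials in the $t_i$ have infinite or infinitesimal ratios. Hence the $t_i$ are algebraically independent over $\mathbb Q$, and $m$ is bounded by the transcendence degree.
\end{proof}

\begin{prop}\label{prop:valence}
Let $V\le\sF$ be admissible and let $p,q_1,\dots,q_m\in\sF$. Then $V_p=V\cap pFp^{-1}$ is finitely generated. If $V_p=1$, then the set
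\[
\{\lim(p^{-1}vq_j):v\in V,\ 1\le j\le m\}
\]
is finite.
\end{prop}

\begin{proof}
Let $\lambda$ be the maximum of $|p^{-1}sp|$ over a finite generating set of $V$. If $\lambda$ is finite, then $V=V_p$ and both assertions are clear. Otherwise rescale $T_B$ by $1/\lambda$ and take the ultralimit based at $p$. This is an $\R$-tree on which $V$ acts without fixing the base point $\bar p$. Each $q_j$ defines a point or an end $\bar q_j$. Let $T_0$ be the minimal subtree of $V$, or a fixed point if there is one, and let $V_1$ be the stabilizer of $\bar p$.

The group $V_1$ is finitely generated. This is clear if $V$ is cyclic, and otherwise it follows from Proposition~\ref{prop:trees}(2) when $\bar p\in T_0$. If $\bar p\notin T_0$, any two elements of $V_1$ fix a common arc starting at $\bar p$. Since the tree is a limit of free actions they commute, so $V_1$ is cyclic.

The directions at $\bar p$ that meet $T_0$ form finitely many $V_1$-orbits. Indeed, there is only one if $\bar p\notin T_0$, and at a branch point of $T_0$ we apply Proposition~\ref{prop:trees}(2). Suppose that $v\bar q_j$ lies in none of these directions. Then $v^{-1}\bar p$ is the point at distance $d(\bar p,T_0)$ from $T_0$ on the geodesic joining the closure of $T_0$ to $\bar q_j$. For fixed $j$, all such $v$ therefore lie in one right coset of $V_1$.

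If two elements of $\sF$ define the same direction at $\bar p$, then the geodesics from $p$ to them share an initial segment of infinite length, so they give the same limit. Consequently the set in the statement is unchanged if we replace $V$ by $V_1$, and the $q_j$ by finitely many suitable points $vq_j$. Moreover $V_p\le V_1$, and the displacement of $p$ by generators of $V_1$ is infinitesimal compared with $\lambda$. By Lemma~\ref{lem:scales} for $p^{-1}Vp$, finitely many such replacements lead to the case of finite $\lambda$.
\end{proof}

Let $M\le G$. A finitely generated subgroup of $F$ is \emph{$M$-periodic} if the conjugacy class of each of its elements has a finite $M$-orbit.

\begin{prop}\label{prop:periodic}
Every $M$-periodic subgroup lies in a maximal one. The maximal ones fall into finitely many conjugacy classes, and some subgroup of finite index in $M$ acts trivially on each of them.
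\end{prop}

\begin{proof}
By B.~H.~Neumann's lemma, any finite set of conjugacy classes with infinite orbits can be moved off any given finite set by an element of $M$. So there are $\varphi_n\in M$ such that $\|\varphi_n(w)\|\to\infty$ whenever $[w]$ has an infinite orbit. Along a non-principal ultrafilter, representatives of the $\varphi_n$ define $\alpha:F\to\sF$. A finitely generated subgroup $A$ is then periodic if and only if $\|\alpha(w)\|$ is finite for all $w\in A$.

Let $\lambda(A)$ be the minimum, over base points, of the maximal displacement under $\alpha$ of a finite generating set of $A$. As usual for trees, it is comparable to the largest translation length of a generator or of a product of two generators. Thus $A$ is periodic if and only if $\lambda(A)$ is finite.

Suppose that $\lambda(A)$ is infinite. If $A$ is cyclic, it has no non-trivial periodic subgroup. Otherwise rescaling by $1/\lambda(A)$ gives a non-trivial very small $A$-tree in which every periodic subgroup of $A$ fixes a point. Its point stabilizers $A'$ are finitely generated, finite in number up to conjugacy, and have infinitesimal $\lambda(A')/\lambda(A)$. Start with $A=F$ and iterate. By Lemma~\ref{lem:scales} the process stops. It gives a finite list of periodic subgroups into which every periodic subgroup can be conjugated. No finitely generated subgroup of $F$ is conjugate to a proper subgroup of itself, so the first two assertions follow.

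Finally, the $M$-images of a generating tuple of a periodic subgroup have bounded minimal displacement in $T_B$. Hence they are finite in number up to conjugacy.
\end{proof}

\section{Geodesic currents}

In this section $A$ is a non-trivial free group of finite rank. A \emph{line} is an ordered pair of distinct points of $\partial A$, and $\partial^2A$ is the space of lines. Given a basis, a line is realized as an oriented geodesic in the Cayley tree. The \emph{cylinder} of an oriented segment is the set of lines that contain it. The cylinder of a reduced word $u$ is that of $[1,u]$.

We use \emph{bounded cancellation}~\cite{Co} in the following form. For two bases, the realizations of a line are at Hausdorff distance bounded in terms of the bases alone. Nearest point projection between them is an orientation-preserving quasi-isometry with uniform constants.

\begin{defn}[Geodesic currents]
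A \emph{current} on $A$ is an $A$-invariant Radon measure on $\partial^2A$. We do not require invariance under the flip.
\end{defn}

The set $\Sigma$ of lines through the vertex $1$ is the space of bi-infinite reduced words. Restriction to $\Sigma$ identifies currents with finite measures that are invariant under the shift $\sigma$. We write $\mu(u)$ for the measure of the cylinder of $u$. A current is \emph{ergodic} if this measure is ergodic, and \emph{deterministic} if it has zero entropy. Zero entropy means that almost every line is determined by its backward endpoint, so neither notion depends on the basis.

A \emph{free factor system} is a set of conjugacy classes $\{[A_1],\dots,[A_s]\}$, with $s\ge0$, where the $A_i$ are non-trivial and $A=A_1*\dots*A_s*A'$. It is \emph{proper} if it is not $\{[A]\}$. It \emph{carries} the lines in the translates of the sets $\partial^2A_i$, and the currents concentrated on these lines. Chains of free factor systems have bounded length. Any two systems have a meet, which carries exactly the lines carried by both \cite[I, Section~2.6]{BFH}.

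\subsection{Whitehead graphs}

The \emph{Whitehead graph} of $\mu$ in a basis has the basis letters and their inverses as vertices. It has an edge $\{b^{-1},c\}$ for each reduced word $bc$ with $\mu(bc)>0$. We call $\mu$ \emph{tight} if, in some basis, this graph is connected and has no cut vertex.

The next proof uses the fact that a Whitehead move at a cut vertex only deletes letters. For cyclic words this was observed by Ascari~\cite{As}.

\begin{lem}\label{lem:whitehead}
Let $A$ have rank at least two, and let $\mu$ be a current that is not tight. Then $\mu=\mu'+\mu''$, where $\mu'$ is a finite sum of ergodic deterministic currents and $\mu''$ is carried by a proper free factor system.
\end{lem}

\begin{proof}
A current with a disconnected Whitehead graph is carried by a proper free factor system. To see this, blow up the vertex of the rose to an edge according to the disconnection; almost no line crosses the new edge. We may thus assume that in every basis the Whitehead graph of $\mu$ is connected and has a cut vertex.

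Let $a$ be a cut vertex. Let $Z$ be a component of its complement that does not contain $a^{-1}$, and let $\chi$ be the indicator function of $Z$. Define an automorphism $\tau$ on letters by
\[
\tau(b)=a^{\chi(b)}\,b\,a^{-\chi(b^{-1})}.
\]
Call a two-letter word $bc$ \emph{crossing} if $\chi(b^{-1})\ne\chi(c)$. Applying $\tau$ inserts nothing between the letters of a non-crossing word. All edges leaving $Z$ end at $a$. So a crossing word of positive measure is either $ba$ with $b^{-1}\in Z$, or $a^{-1}c$ with $c\in Z$, and $\tau$ deletes its letter $a^{\pm1}$.

The vertex $a^{-1}$ is neither in $Z$ nor adjacent to $Z$. Hence no two adjacent letters are deleted, and two letters brought together by a deletion form a crossing word. In particular they do not cancel. Thus, for almost every $x\in\Sigma$, the reduced word $\tau(x)$ is a subsequence of $x$. Its crossing subwords mark exactly the places of the deletions, and each of them determines the deleted letter.

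Repeat the construction with $\tau\mu$, and so on. We get sets $Z_0,Z_1,\dots$ and, for almost every $x$, bi-infinite sets $\Z=S_0(x)\supseteq S_1(x)\supseteq\cdots$ of positions of surviving letters. Call the positions in $\bigcap_nS_n(x)$ \emph{persistent}. Let $\mu''$ be the restriction of $\mu$ to the lines that have a persistent position, and put $\mu'=\mu-\mu''$.

By recurrence, $\mu''$-almost every line has persistent positions unbounded in both directions. Let $W$ be the set of words $bc$ that are formed with positive probability by consecutive persistent letters. For large $n$, each word in $W$ occurs on consecutive positions of $S_{n+1}$ with frequency bounded below. The frequency of $S_n\smallsetminus S_{n+1}$ tends to zero. Hence there is $n_0$ such that no word in $W$ is crossing for $Z_n$ when $n\ge n_0$.

The last deletion between two consecutive persistent letters makes them a crossing word. So, almost surely, that deletion happens before step $n_0$. After $n_0$ steps the image of $\mu''$ therefore has only words of $W$ as two-letter subwords. No edge of its Whitehead graph leaves $Z_{n_0}$, and so $\mu''$ is carried by a proper free factor system.

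For $\mu'$, the frequency $\epsilon_n$ of $S_n$ tends to zero. Cut $x$ into blocks that begin at the positions of $S_n$. By induction on $n$, a block is determined by its first letter and the first letter of the next block. So there are at most $D=(2\,\mathrm{rank}\,A)^2$ blocks $\beta_{n,j}$. Moreover, $x$ is determined by $S_n$ and the letters at these positions. Letting $n\to\infty$ shows that $\mu'$ has zero entropy.

Pass to a subsequence along which the frequency of each word $u$ in $\beta_{n,j}$ converges to a number $f_j(u)$. Let $\zeta\le\mu'$ be a current. Up to $O(|u|\epsilon_n)$, the number $\zeta(u)$ is a linear combination of these frequencies, with bounded coefficients that do not depend on $u$. Hence $\zeta$ lies in the span of the $f_j$. It follows that $\mu'$ has at most $D$ ergodic components.
\end{proof}

\begin{lem}\label{lem:tight}
Let $\mu$ be a tight current without atoms, and let $\mathcal P\subseteq\partial^2A$ be a closed invariant set with $\mu(\mathcal P)=0$. One can assign to $(A,\mu,\mathcal P)$ a non-empty finite set of non-trivial conjugacy classes whose axes are not in $\mathcal P$. The assignment is natural under isomorphisms and is unchanged when $\mu$ is rescaled.
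\end{lem}

\begin{proof}
For a non-empty proper clopen set $D\subseteq\partial A$, let $Cr(D)$ be the compact set of lines with exactly one endpoint in $D$. For $\delta>0$ put
\[
E_\delta(D)=\{[h]: h\ne1,\ \text{the axis of $h$ is not in }\mathcal P,\ \mu(Cr(D)\cap hCr(D))\ge\delta\}.
\]
This set is finite. Indeed, the intersection is covered by boundedly many cylinders of segments of length $|h|-O(1)$. Their measures tend to zero uniformly, since $\mu$ has no atoms.

We claim that, for small $\delta$, a single finite set meets $E_\delta(D)$ for every $D$. Use a basis that shows $\mu$ to be tight, and color the points of $\partial A$ according to membership in $D$. Take a minimal finite subtree such that every complementary branch has monochromatic boundary. Let $v$ be a leaf of it, or its only vertex. All directions at $v$, except the one pointing into the subtree if there is one, are monochromatic. By minimality both colors occur among them. The Whitehead graph stays connected when one vertex is removed. Hence $Cr(D)$ contains a translate of the cylinder $U$ of a two-letter word of positive measure.

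Extend this word to a word $u$ of positive measure whose cylinder misses $\mathcal P$. By recurrence there is $h\ne1$ that, with positive probability, carries $[1,u]$ to a later segment of the same line. Then $\mu(U\cap hU)>0$. The axis of $h$ contains $[1,u]$, so it is not in $\mathcal P$. There are only finitely many two-letter words, and the claim follows.

Let $\delta^*$ be the supremum of the $\delta$ for which such a finite set exists. Then $0<\delta^*<\infty$. Consider the sets of least cardinality that meet every $E_{\delta^*/2}(D)$. There are finitely many of them. Indeed, after enumerating the sets $D$, each can be built by repeatedly choosing an element of the first set $E_{\delta^*/2}(D)$ not yet met. Their union is the required set.
\end{proof}

\subsection{First return loops}

Let $\mu$ be a non-zero current, and let $\PP$ be its normalized restriction to $\Sigma$. Number the vertices of $x\in\Sigma$ by $\Z$, with the vertex $1\in A$ at position $0$. For $i<j$, let $h(x;i,j)\in A$ be the element that carries the segment $[i,j]$ to the next segment of $x$ with the same label. It exists almost surely. Put $s_n=\sum_{k\le n}1/k$ and
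\[
\nu_n=\frac1{s_n}\sum_{k=1}^n\frac1k\int_\Sigma\delta_{[h(x;0,k)]}\,d\PP(x).
\]

\begin{lem}\label{lem:loops}
Suppose that $\mu$ is ergodic, deterministic and has no atoms. Let $\nu_n'$ be defined in the same way from a second basis. Then $\|\nu_n-\nu_n'\|_1\to0$.
\end{lem}

\begin{proof}
Fix $K$, and put $J^-=[K,k-K]$ and $J^+=[-K,k+K]$. We claim that, with probability tending to $1$ as $k\to\infty$:
\begin{itemize}
\item[(a)] the label of $J^-$ has no period $\le K$;
\item[(b)] the element $h(x;K,k-K)$ carries all of $J^+$ into $x$.
\end{itemize}
Statement (a) holds because $\mu$ has no atoms. Since the entropy is zero, the conditional entropy of the label of $J^+$ given that of $J^-$ tends to zero. So the first label is a fixed function of the second, outside a set of probability $o(1)$. The map that shifts $x$ to the next occurrence of the label of $J^-$ is a first return map on each cylinder, and so it preserves $\PP$. Thus both $x$ and its image avoid the exceptional set with probability $1-o(1)$. This gives (b).

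Assume (a) and (b). By (b),
\[
h(x;i,k+j)=h(x;0,k)\qquad\text{for }|i|,|j|\le K.\tag{$\dag$}
\]
Let $x'$ be the realization of $x$ in the second basis. Let $\pi$ send each vertex of $x'$ to the position of the nearest vertex of $x$. Suppose that $\pi(p)=0$ and $\pi(q)=k$, and that $K$ is large in terms of the two bases. By bounded cancellation, the cylinder of $[p,q]\subseteq x'$ contains that of $J^+$ and is contained in that of $J^-$. By (a), the occurrences of the label of $J^-$ are more than $K$ apart, so they come in the same order along $x$ and $x'$. Therefore the first return element of $[p,q]$ along $x'$ is also $h(x;0,k)$.

Let $a(x)$ be the number of vertices $p$ of $x'$ with $\pi(p)=0$. This function is bounded. By invariance of $\mu$, its mean $c$ is the ratio $\mu(\Sigma')/\mu(\Sigma)$, where $\Sigma'$ refers to the second basis. For the same reason, $\nu'_n$ is obtained as follows: sum the point masses at the first return classes of all segments $[p,q]\subseteq x'$ with $\pi(p)=0$ and length $l\le n$, with weights $1/(c\,s_nl)$, and integrate against $\PP$.

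For large $k=\pi(q)$ the ratio $l/k$ is uniformly bounded above and below, and it tends to $c$ almost surely by the ergodic theorem. Replacing the condition $l\le n$ by $k\le n$ costs $O(1/s_n)$. Hence, up to $o(1)$ in norm,
\[
\nu_n'=\frac1{s_n}\sum_{k=1}^n\frac1k\int_\Sigma\frac{a(x)\,a(\sigma^kx)}{c^2}\,\delta_{[h(x;0,k)]}\,d\PP(x).
\]
For $0\le i,j<K$, substitute $(\sigma^ix,k+j-i)$ for $(x,k)$. By $(\dag)$, the same formula holds up to $o(1)$ with numerator $a(\sigma^ix)\,a(\sigma^{k+j}x)$. Averaging over $i$ and $j$ replaces $a$ by $a_K=\frac1K\sum_{0\le i<K}a\circ\sigma^i$. It follows that
\[
\limsup_{n\to\infty}\|\nu_n-\nu_n'\|_1\le 2c^{-2}\|a\|_\infty\|a_K-c\|_{L^1(\PP)}.
\]
The right-hand side tends to zero as $K\to\infty$.
\end{proof}

\subsection{From currents to conjugacy classes}

\begin{prop}\label{prop:currents}
Let $\mathcal P\subseteq\partial^2F$ be a closed $F$-invariant set that is preserved by $M_0\le G$. There is an asymptotically $M_0$-equivariant sequence of Borel maps from the set of projective classes of non-zero currents $\mu$ with $\mu(\mathcal P)=0$, to the probability measures on the set of non-trivial conjugacy classes whose axes are not in $\mathcal P$.
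\end{prop}

\begin{proof}
Consider pairs $(A,\mu)$, up to conjugacy, where $A$ is a free factor of $F$ and $\mu$ is a non-zero current on $A$ with $\mu(\mathcal P\cap\partial^2A)=0$. Call such a pair \emph{terminal} if $\mu$ has an atom, or is tight, or is ergodic and deterministic. To a terminal pair we assign measures by the first of the following rules that applies.

If $\mu$ has atoms, those of maximal weight form finitely many orbits, and they are axes. Take the uniform measure on the classes of the positive generators of their stabilizers.

If $\mu$ is tight, take the uniform measure on the set given by Lemma~\ref{lem:tight}.

Otherwise take the measures $\nu_n$ of Lemma~\ref{lem:loops}, with respect to a basis chosen once for each conjugacy class of free factors. By that lemma they are asymptotically equivariant. The axis of $h(x;0,k)$ contains the segment $[0,k]$ of $x$, and the cylinder of this segment misses $\mathcal P$ with probability $1-o(1)$. So the classes with axis in $\mathcal P$ have mass $o(1)$, and we move this mass to some fixed allowed class.

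Now let $(A,\mu)$ be non-terminal. Then $A$ has rank at least two. Consider the free factor systems $\mathcal F$ of $A$ such that the restriction of $\mu$ to the lines not carried by $\mathcal F$ is a finite sum of ergodic deterministic currents. This collection is closed under meets, so it has a least element $\mathcal F_0$. By Lemma~\ref{lem:whitehead}, $\mathcal F_0$ is proper. If $\mathcal F_0$ is empty, replace $\mu$ by its finitely many ergodic components, which give terminal pairs. Otherwise replace $(A,\mu)$ by the pairs $(A',\mu|_{\partial^2A'})$ with $[A']\in\mathcal F_0$. These currents are non-zero by minimality, and each $A'$ has smaller rank.

Starting from $(F,\mu)$, we reach in this canonical way a non-empty finite collection of terminal pairs. Average the measures assigned to them. The result does not depend on the scale of $\mu$. It is Borel in $\mu$, because entropy and ergodic decomposition are Borel, and all other steps impose countably many Borel conditions on objects from countable sets.
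\end{proof}

\section{Relative currents}

\begin{conv}\label{conv}
Let $C_1,\dots,C_r$, with $r\ge0$, be non-trivial proper finitely generated subgroups of $F$ that form a \emph{malnormal} family. This means that $yC_iy^{-1}\cap C_j\ne1$ implies $i=j$ and $y\in C_i$. The conjugates of the $C_i$ are called \emph{peripheral subgroups}. Let $M_0\le G$ act trivially on each $C_i$. Let $I$ be the $M_0$-set of pairs $(u,v)\in F^2$, up to simultaneous conjugation, such that $\langle u,v\rangle$ is non-trivial and lies in no peripheral subgroup.
\end{conv}

For a peripheral subgroup $P$, let $T_P\subseteq T_B$ be its minimal subtree. A segment or line is \emph{peripheral} if it lies in some $T_P$, and a word is peripheral if it labels such a segment. By malnormality there is $L\ge2$ such that distinct subtrees $T_P$ share fewer than $L-1$ edges. A \emph{break} is a non-peripheral segment of length $L$. A line, a ray, or a segment of length at least $L$ lies in some $T_P$ if and only if it contains no break.

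In particular, the set $\mathcal P$ of peripheral lines is closed. Let $U_0$ be the union of the cylinders of the non-peripheral words of length $L$. Its translates cover $\partial^2F\smallsetminus\mathcal P$.

\begin{defn}[Relative currents, see \cite{Gup,Gue}]
A \emph{relative current} is an $F$-invariant Radon measure on $\partial^2F\smallsetminus\mathcal P$.
\end{defn}

Thus $\mu(U_0)$ is finite, but $\mu(\Sigma)$ may be infinite.

\begin{prop}\label{prop:relative}
There is an asymptotically $M_0$-equivariant sequence of Borel maps from the set of projective classes of non-zero relative currents to $\Prob(I)$.
\end{prop}

\begin{proof}
If $\mu(\Sigma)<\infty$, then $\mu$ is an ordinary current with $\mu(\mathcal P)=0$. In this case apply Proposition~\ref{prop:currents} and send $[h]$ to the pair $(h,h)$. Assume from now on that $\mu(\Sigma)=\infty$.

The group $F$ acts freely on the set of pairs $(P,v)$, where $P$ is peripheral and $v$ is a vertex of $T_P$. So we can choose elements $c(P,v)\in P\smallsetminus\{1\}$ equivariantly under conjugation. If $P\ne P'$, then $(c(P,v),c(P',v'))$ defines an element of $I$.

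Let $\Phi$ represent $\varphi\in M_0$, and suppose that $\Phi$ acts on $C_i$ as conjugation by $u_i$. On $P=yC_iy^{-1}$ it then acts as conjugation by $u_P=\Phi(y)u_iy^{-1}$. The isometry $u_P:T_P\to T_{\Phi(P)}$ is at bounded distance from $\Phi$, uniformly in $P$. By bounded cancellation there is a constant $K$ such that, for all $P$, $v$ and every line $x$,
\[
\begin{gathered}
\Phi(c(P,v))=c(\Phi(P),u_Pv),\quad\text{and}\\
u_P(x\cap T_P)\text{ and }\Phi(x)\cap T_{\Phi(P)}\text{ differ by at most $K$ edges.}
\end{gathered}\tag{$\ast$}
\]

\smallskip\noindent
\emph{Case 1: the lines with finitely many breaks have positive measure.} These are the lines that run from $\partial P$ to $\partial P'$, for distinct peripheral subgroups $P$ and $P'$. The group $F$ acts freely on them. Those whose first break starts at $1$ form a fundamental domain, which lies in $U_0$. So $\mu$ induces a canonical probability measure on their set of orbits.

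Choose $x$ according to this measure. Choose $v$ and $v'$ independently and uniformly among the first $n$ vertices of the rays $x\cap T_P$ and $x\cap T_{P'}$. Let $\nu_n(\mu)$ be the law of $(c(P,v),c(P',v'))$ in $I$. By $(\ast)$, the equivariance error is $O(K/n)$.

\smallskip\noindent
\emph{Case 2: almost every line has infinitely many breaks.} Since $\mu(U_0)<\infty$, almost every line has infinitely many breaks in each direction. So the shift is conservative, and almost surely all segments $x\cap T_P$ are finite.

For $k\ge L$, let $Y_k$ be the set of $F$-orbits of pairs $(x,P)$ such that $x\cap T_P$ has length at least $k$. We identify $Y_k$ with a subset of $\Sigma$ by letting this segment start at position $0$, and we put $m_k=\mu(Y_k)$. A break then starts at position $-1$, so $m_k\le\mu(U_0)$. Every position either starts a break or lies in a segment $x\cap T_P$ of length at least $L$. Thus $\mu(\Sigma)=\infty$ implies
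\[
\sum_{k\ge L}m_k=\infty .
\]

The first return map of $Y_k$ preserves the measure. It sends $(x,P)$ to $(x,P')$, where $T_{P'}$ is the next subtree that shares at least $k$ edges with $x$. Choose $v$ and $v'$ independently and uniformly in $x\cap T_P$ and $x\cap T_{P'}$. Let $\theta_k(\mu)$ be the resulting distribution of $(c(P,v),c(P',v'))$. It is a measure on $I$ of mass $m_k$.

We compare $\varphi\theta_k(\mu)$ with $\theta_k(\varphi\mu)$ for large $k$. By $(\ast)$, both $Y_k$ and the preimage under $\Phi$ of the corresponding set for $\varphi\mu$ lie between $Y_{k+K}$ and $Y_{k-K}$. By bounded cancellation, $\Phi$ preserves the order of these long segments along a line. Outside a subset of $Y_{k-K}$ of measure at most $2(m_{k-K}-m_{k+K})$, a point and its successor in $Y_{k-K}$ both lie in $Y_{k+K}$. For such points the two constructions use corresponding pairs $(P,P')$, and by $(\ast)$ the laws of $(v,v')$ differ by $O(K/k)$. Hence
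\[
\|\varphi\theta_k(\mu)-\theta_k(\varphi\mu)\|_1=O\big(m_{k-K}-m_{k+K}+Km_k/k\big).
\]
The differences $m_{k-K}-m_{k+K}$ are summable, and $\sum_{k\le n}m_k/k=o(\sum_{k\le n}m_k)$. Therefore the measures
\[
\nu_n(\mu)=\sum_{k=L}^n\theta_k(\mu)\Big/\sum_{k=L}^nm_k
\]
are asymptotically equivariant.
\end{proof}

\section{The two-sided action}

\subsection{Statement of the main result}

We can now give the general form of our theorem, in the notation of Definition~\ref{defn:X}.

\begin{thm}\label{thm:main}
Let $N\ge2$ and $G=\Out(F_N)$. For every subgroup $\Gamma\le G\times G$, the two-sided action of $\Gamma$ on the compact space $X_\Gamma\subseteq\beta G$ is topologically amenable.
\end{thm}

\begin{rem}
An amenable action has amenable point stabilizers. So $X_\Gamma$ is the largest closed invariant subset of $\beta G$ on which $\Gamma$ could act amenably.
\end{rem}

In the next two subsections we keep Convention~\ref{conv}. For a non-peripheral word $u$ and $x,y\in F$, let $d_u(x,y)$ be the number of occurrences of $u$ and of $u^{-1}$ in the reduced word $x^{-1}y$. Let $d_0$ be the sum of the $d_u$ over all non-peripheral $u$ of length $L$. Each $d_u$ is monotone under inclusion of segments, is additive along geodesics up to a bounded error, and satisfies $d_u\le C_ud_0+C_u$ for some constant $C_u$. For $d_0$ the additive error is at most $2L$.

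Define the \emph{relative length} of $g\in G$ by
\[
\lambda(g)=\min_{\hat g}\ \max_{b\in B}\ d_0(1,\hat g(b)),
\]
where $\hat g$ ranges over the automorphisms that represent $g$. From now on $\hat g$ denotes a fixed minimizer. Let $X^\infty$ be the Borel set of all $\omega\in\beta G$ with $\lim_\omega\lambda=\infty$.

For $w\ne1$, let $\eta_w$ be the counting current of $w$. Thus $\eta_w(u)$ is the number of occurrences of $u$ and $u^{-1}$ per period along the axis of $w$. Put $\eta_1=0$.

\begin{lem}\label{lem:axis}
Let $x,y\in F$, and let $w\ne1$ satisfy $d_0(x,wx)\le D$ and $d_0(y,wy)\le D$. Then $\eta_w(U_0)\le D+2L$, and $[x,y]$ lies on the axis of $w$ apart from two end segments of $d_0$-length at most $D$. If $d_0(x,y)>4D+10L$, then any two such elements commute.
\end{lem}

\begin{proof}
The segment $[x,wx]$ contains the bridge from $x$ to the axis, as well as one period of the axis. The same holds for $y$, and the first assertions follow. Under the last hypothesis, the axes of two such elements share a segment of $d_0$-length greater than $2D+6L$. This segment is longer than the sum of their translation lengths. So a commutator of the two elements, or of their inverses, fixes a vertex and is trivial.
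\end{proof}

\subsection{The case of unbounded relative length}

\begin{prop}\label{prop:unbounded}
The set $X^\infty$ is invariant under $M_0\times G$, and $X^\infty\amap I$, where $M_0\times G$ acts on $I$ through its first factor.
\end{prop}

\begin{proof}
Let $\omega\in X^\infty$. The ultralimit of $(F,d_0/\lambda(g))$, based at $1$, is an $\R$-tree on which $F$ acts through the automorphisms $\hat g$. By the choice of $\hat g$ there is no global fixed point. Let $T_\omega$ be the minimal subtree.

The tree $T_\omega$ is very small. Indeed, by Lemma~\ref{lem:axis}, an arc fixed by $w\ne1$ is a limit of segments of the axes of the $\hat g(w)$. Hence $w$ fixes no tripod, and every root of $w$ fixes the arc. By the same lemma, arc stabilizers are abelian.

Let $U\subseteq\partial^2F\smallsetminus\mathcal P$ be compact and open. Write $U$ as a disjoint union of cylinders of segments with labels $u_1,\dots,u_s$. These words are non-peripheral, since a peripheral segment extends to a peripheral line. Then
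\[
d_U=\lim_\omega\frac{1}{\lambda(g)}\sum_jd_{u_j}
\]
is a subordinate pseudo-metric on $T_\omega$, because the bounded errors disappear in the limit. Subdividing a cylinder changes the counts by a bounded amount, so $d_U$ does not depend on the decomposition. It is finitely additive and $F$-invariant as a function of $U$, and $d_{U_0}$ is the metric of $T_\omega$. The translation length function of $d_U$ is
\[
\ell^\omega_U(w)=\lim_\omega\frac{\eta_{\hat g(w)}(U)}{\lambda(g)},
\]
since $d_u(1,w^2)-d_u(1,w)=\eta_w(u)+O(|u|)$ for all $w$. In particular $\ell_U^\omega\in\mathcal K(T_\omega)$.

It follows that $\omega\in X^\infty$ if and only if $\lim_\omega\eta_{\hat g(w)}(U)=\infty$ for some $w$ and $U$. This condition is invariant under $M_0\times G$.

By Lemma~\ref{lem:cone}, the linear functionals on the span of $\mathcal K(T_\omega)$ that are non-negative on $\mathcal K(T_\omega)$ form a pointed cone with finitely many extreme rays. For $f\ne0$ on such a ray put
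\[
\mu_f(U)=f(\ell_U^\omega).
\]
This is a non-negative, finitely additive, $F$-invariant function on compact open sets, and so it defines a relative current. It is non-zero, because $\ell^\omega_{U_0}$ is in the relative interior of the cone. We obtain a non-empty finite set $\mathcal M(\omega)$ of projective relative currents.

Let $\omega'=\varphi\omega\psi^{-1}$, where $(\varphi,\psi)\in M_0\times G$. Each of the sets $U_0$ and $\varphi^{-1}U_0$ is covered by finitely many translates of the other. Since $\ell_{U_0}^\omega$ and $\ell_{U_0}^{\omega'}$ are both finite and non-zero, the ratio $\lambda(g)/\lambda(\varphi g\psi^{-1})$ has a finite positive $\omega$-limit $c$. Thus
\[
\ell_U^{\omega'}=c\,\ell^\omega_{\varphi^{-1}U}\circ\psi^{-1}\qquad\text{for all }U.
\]
The same covering property shows that $d_{\varphi^{-1}U_0}$ is bi-Lipschitz to $d_{U_0}$. By Proposition~\ref{prop:trees}(1), $T_{\omega'}$ is therefore the tree $T_\omega$ with the metric $c\,d_{\varphi^{-1}U_0}$ and with the action twisted by $\psi^{-1}$. The two metrics have the same subordinate pseudo-metrics, so $\mathcal K(T_{\omega'})=\mathcal K(T_\omega)\circ\psi^{-1}$. Consequently
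\[
\mathcal M(\varphi\omega\psi^{-1})=\varphi\,\mathcal M(\omega).
\]

The map $\mathcal M$ is Borel. Indeed, the numbers $\ell_U^\omega(w)$ are continuous in $\omega$. The length functions of the subordinate pseudo-metrics $d'\le d$ on a tree $(T,d)$ form a compact subset of $\R^F$ that generates $\mathcal K(T)$. By taking ultralimits one sees that this set has closed graph as a function of $T$. So the cone and its facets depend in a Borel way on $T$.

Now average over $\mathcal M(\omega)$ the measures given by Proposition~\ref{prop:relative}.
\end{proof}

\subsection{The case of bounded relative length}

\begin{prop}\label{prop:bounded}
Every subgroup $\Gamma\le M_0\times G$ acts amenably on $X_\Gamma\smallsetminus X^\infty$.
\end{prop}

\begin{proof}
The principal ultrafilters in $X_\Gamma$ are covered by Lemma~\ref{lem:rigid}. Let $Y$ be the set of non-principal $\omega\in X_\Gamma\smallsetminus X^\infty$. We will encode each $\omega\in Y$ by a finite table whose stabilizer consists of $\omega$-rigid elements.

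\smallskip\noindent
\emph{Step 1: a simplicial tree.} Take ultrapowers along $\omega$. Let $\Lambda\le\sF$ be the image of $F$ under the homomorphism defined by the $\hat g$. Form the bipartite graph whose vertices are the cosets $xF$ and $x\,\sC_i$, for $x\in\sF$, and whose edges are the cosets $xC_i$. Incidence is given by inclusion.

This graph is a forest. Indeed, a path without backtracking from $F$ to a vertex $xF$ gives an expression $x=y_0z_1y_1\cdots z_sy_s$, with $y_j\in F$ and $z_j\in\sC_{i_j}\smallsetminus C_{i_j}$. Each $z_j$ has infinite length. Consecutive factors $z_j$ run, up to finite error, along distinct peripheral subtrees, so the cancellation between them is finite. Hence $x\notin F$ when $s\ge1$.

Two vertices $xF$ and $yF$ lie in the same component if and only if $d_0(x,y)$ is finite. The reason is that a word with boundedly many breaks is a product of boundedly many letters and elements of the $C_i$, and conversely. Since $\omega\notin X^\infty$, the group $\Lambda$ preserves the component of $F$. It is non-abelian, so by Lemma~\ref{lem:axis} it preserves no other component.

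The group $\Lambda$ fixes no vertex $xF$, since $\omega$ is non-principal. It fixes no vertex $x\,\sC_i$, since $\hat g$ is onto and $C_i\ne F$. Let $S$ be its minimal subtree, which has finitely many orbits of edges. The stabilizers of the vertices $xF$ are finitely generated by Proposition~\ref{prop:valence}. By Howson's theorem so are the edge stabilizers. As $\Lambda$ is finitely generated, all vertex stabilizers are finitely generated.

\smallskip\noindent
\emph{Step 2: tables.} A \emph{marking} of $\omega$ is a list $(x_1,i_1),\dots,(x_m,i_m)$ such that the edges $e_j=x_jC_{i_j}$ represent each $\Lambda$-orbit of edges of $S$ exactly once. Its \emph{table} consists of the indices $i_j$ and the sets
\[
D_{jk}=F\cap x_j^{-1}\Lambda x_k .
\]
Each $D_{jk}$ is empty or a coset of a finitely generated subgroup of $F$. So there are countably many possible tables. The table does not change when some $x_j$ is multiplied on the left by an element of $\Lambda$.

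Call two tables \emph{equivalent} if they differ by a reordering and by a change $D_{jk}\mapsto c_j^{-1}D_{jk}c_k$, with $c_j\in C_{i_j}$. The tables of all markings of $\omega$ form exactly one equivalence class $\mathcal D(\omega)$.

Consider the tuples $(\Phi,u_1,\dots,u_r,\psi)$ such that $\Phi\in\Aut(F)$, $([\Phi],\psi)\in\Gamma$, and $\Phi$ acts on $C_i$ as conjugation by $u_i$. They form a group under the product
\[
(\Phi,(u_i),\psi)\,(\Phi',(u_i'),\psi')=(\Phi\Phi',(\Phi(u_i')u_i),\psi\psi').
\]
Let $\widehat\Gamma$ be its quotient by the normal subgroup of all $(\mathrm{ad}_y,y,\dots,y,1)$ with $y\in F$. Then $\widehat\Gamma$ is an extension of $\Gamma$ with abelian kernel, and it acts on $Y$ through $\Gamma$. It suffices to show that this action is amenable.

The map $(x,i)\mapsto(\Phi(x)u_i,i)$ commutes with right multiplication by $\sC_i$. It induces an automorphism of the forest that takes the minimal subtree of $\Lambda$ to that of $\Phi(\Lambda)$. Under the natural identification of ultrapowers, the group attached to $[\Phi]\omega\psi^{-1}$ is conjugate to $\Phi(\Lambda)$. Hence $\mathcal D$ is equivariant for the action of $\widehat\Gamma$ on tables given by
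\[
D_{jk}\longmapsto u_{i_j}^{-1}\Phi(D_{jk})u_{i_k}.
\]

All constructions in this proof are Borel in $\omega$. To see this, factor each $\hat g(b)$ into the least number of letters and elements of the $C_i$. The pattern of these factorizations is $\omega$-almost everywhere constant, which gives a countable Borel partition of $Y$. On each piece, the factors define finitely many elements of $\sF$, and every edge of $S$ is represented by a word in these elements and in $B$. That such a word has a given value in $F$, lies in $\sC_i$, or has a given prefix is a clopen condition on $\omega$. Our constructions use only countably many conditions of this kind.

By Lemma~\ref{lem:reduce}(3), we may now fix a class $\mathcal D$ and consider the action of its stabilizer $\widehat\Gamma_{\mathcal D}$ on the fiber $Y_{\mathcal D}$.

\smallskip\noindent
\emph{Step 3: we have $Y_{\mathcal D}\amap\mathcal D$.} Fix a basis of each $C_i$. Right multiplication makes every edge $e=xC_i$ of $S$ the vertex set of a Cayley tree $R_e$. These trees are respected by $\Lambda$ and by the maps of Step~2. For each $n$ we choose a random point of $e$, modulo the stabilizer $\Lambda_e$.

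If $\Lambda_e\ne1$, choose uniformly one of the finitely many $\Lambda_e$-orbits of vertices in the minimal subtree of $\Lambda_e$ in $R_e$.

Suppose that $\Lambda_e=1$. Every other edge $yC_i$ of $S$ at the vertex $x\,\sC_i$ determines an end of $R_e$, namely the one given by $\lim(x^{-1}y)\in\partial C_i$. There is at least one such edge, since $S$ is minimal. Apply Proposition~\ref{prop:valence} to the stabilizer of this vertex, with $p=x$ and with the $q_j$ representing the orbits of incident edges. It shows that only finitely many ends arise. Choose one of them uniformly. Then choose uniformly one of the first $n$ vertices on the ray from a base point of $R_e$ to that end. Changing the base point changes the resulting law by $O(1/n)$.

Make these choices independently for the different orbits of edges, and order the orbits uniformly at random. We get a random marking. The law of its table belongs to $\Prob(\mathcal D)$. Only the base points were not canonical, so these laws are asymptotically equivariant as $n\to\infty$.

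\smallskip\noindent
\emph{Step 4: stabilizers of tables.} Suppose that $(\Phi,(u_i),\psi)$ fixes a table in $\mathcal D$, and let $\omega\in Y_{\mathcal D}$. We claim that $\varphi=[\Phi]$ is $\omega$-rigid.

Choose a marking of $\omega$ with this table, and let $v\in\Lambda$. Join $e_1$ to $ve_1$ by edges $v_te_{j_t}$ of $S$, for $0\le t\le s$, such that consecutive edges share a vertex. Here $v_t\in\Lambda$, $v_0=1$, $v_s=v$ and $j_0=j_s=1$. Then
\[
x_1^{-1}vx_1=y_1\cdots y_s,\qquad\text{where }y_t=x_{j_{t-1}}^{-1}v_{t-1}^{-1}v_tx_{j_t}.
\]
Write $j=j_{t-1}$ and $k=j_t$. Depending on the type of the shared vertex, either $y_t\in D_{jk}$, or $i_j=i_k$ and $y_t\in\sC_{i_j}$. The element $u_{i_j}^{-1}\Phi(y_t)u_{i_k}$ lies in $D_{jk}$ in the first case, and equals $y_t$ in the second. In both cases it lies in $x_j^{-1}\Lambda x_k$. Multiplying over $t$ gives
\[
u_{i_1}^{-1}\Phi(x_1^{-1}vx_1)u_{i_1}\in x_1^{-1}\Lambda x_1 .
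\]
Thus $z\Phi(\Lambda)z^{-1}\subseteq\Lambda$ for some $z=(z_g)\in\sF$. For each $b\in B$ there is therefore $w_b\in F$ with $z_g\Phi(\hat g(b))z_g^{-1}=\hat g(w_b)$ for $\omega$-almost every $g$. For these $g$, the outer automorphism $g^{-1}\varphi g$ is represented by $b\mapsto w_b$. This proves the claim.

By Lemma~\ref{lem:rigid}, the image in $\Gamma$ of the stabilizer of a table acts amenably on $Y_{\mathcal D}$. The kernel of $\widehat\Gamma\to\Gamma$ is abelian, so by Lemma~\ref{lem:reduce}(2) the stabilizer itself acts amenably. Step~3 and Lemma~\ref{lem:reduce}(2) now show that $\widehat\Gamma_{\mathcal D}$ acts amenably on $Y_{\mathcal D}$.
\end{proof}

\subsection{Induction over McCool groups}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $X=X_\Gamma$ and, for $M\le G$, put $\Gamma(M)=\Gamma\cap(M\times G)$. Suppose that the theorem fails. By Proposition~\ref{prop:known}(2), there is a minimal McCool group $M$ such that $\Gamma(M)$ does not act amenably on $X$. Minimality gives:
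\begin{itemize}
\item[($\ddag$)] If $M'\le M$ fixes a conjugacy class whose $M$-orbit is infinite, then $\Gamma(M')$ acts amenably on $X$.
\end{itemize}
Let $C_1,\dots,C_r$ represent the conjugacy classes of non-trivial maximal $M$-periodic subgroups. Let $M_0\le M$ be a subgroup of finite index that acts trivially on each of them (Proposition~\ref{prop:periodic}). We show that $\Gamma(M_0)$ acts amenably on $X$. By Lemma~\ref{lem:reduce}(2), this is a contradiction.

If $F$ itself is periodic, then $M_0=1$, and Lemma~\ref{lem:rigid} applies.

Suppose next that two distinct maximal periodic subgroups $P$ and $P'$ share an element $c\ne1$. Let $z$ generate the centralizer of $c$. An automorphism that fixes $c$ also fixes $z$. So $\langle P,z\rangle$ and $\langle P',z\rangle$ are periodic, and $z\in P\cap P'$ by maximality. It follows that neither $P$ nor $P'$ is cyclic.

Each $\varphi\in M_0$ thus has a unique representative that is the identity on $P$. On $P'$ this representative is conjugation by $z^{k(\varphi)}$, for a unique integer $k(\varphi)$, and $k:M_0\to\Z$ is a homomorphism. The kernel of $k$ acts trivially on $\langle P,P'\rangle$, which is not periodic. By ($\ddag$), $\Gamma(\ker k)$ acts amenably on $X$. By Lemma~\ref{lem:reduce}(2), so does $\Gamma(M_0)$.

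In the remaining case, distinct maximal periodic subgroups intersect trivially. The normalizer of $C_i$ contains $C_i$ with finite index, so it is periodic and equals $C_i$. We are therefore in the setting of Convention~\ref{conv}. If $(u,v)$ represents an element of $I$, then $\langle u,v\rangle$ is not periodic. By ($\ddag$), the stabilizer of this element in $\Gamma(M_0)$ acts amenably on $X$. Proposition~\ref{prop:unbounded} and Lemma~\ref{lem:reduce}(2) show that $\Gamma(M_0)$ acts amenably on $X\cap X^\infty$. Since $X\subseteq X_{\Gamma(M_0)}$, Proposition~\ref{prop:bounded} shows that it also acts amenably on $X\smallsetminus X^\infty$.
\end{proof}

\section{Biexact subgroups and their von Neumann algebras}\label{sect:app}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $\Gamma=H\times H$, and view $\beta H$ as a closed invariant subset of $\beta G$. Let $\omega\in\beta H\smallsetminus X_\Gamma$. The first projection is injective on $\Gamma_\omega$. By Proposition~\ref{prop:known}(3), there are $(s_1,t_1),(s_2,t_2)\in\Gamma_\omega$ such that $Q=\langle s_1,s_2\rangle$ is free of rank two. The set
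\[
\{g\in H:s_1g=gt_1\text{ and }s_2g=gt_2\}
\]
belongs to $\omega$, and it is a coset of $C_H(Q)$. Hence every ultrafilter on $H$ that contains no $\mathcal G_H$-small set lies in $X_\Gamma$. The first assertion now follows from Theorem~\ref{thm:main}.

Suppose that some $C_H(Q)\in\mathcal G_H$ is not small with respect to a family $\mathcal G$. Then it belongs to an ultrafilter that contains no $\mathcal G$-small set. This ultrafilter is fixed by the diagonal copy of the non-amenable group $Q$. So $H$ is not biexact relative to $\mathcal G$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The implication (1)$\Rightarrow$(2) is Ozawa's theorem~\cite{Oz1}. If $\Z\times F_2\le H$, then $\mathcal L(\Z)$ is diffuse and its relative commutant contains $\mathcal L(F_2)$. This gives (2)$\Rightarrow$(3).

Assume (3). Then every member of $\mathcal G_H$ is a torsion group. It is finite, because $\Out(F_N)$ is virtually torsion-free. The small sets are therefore the finite sets, and Theorem~\ref{thm:A} gives (1).
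\end{proof}

Since $\Aut(F_n)$ embeds in $\Out(F_{n+1})$, both theorems also hold for subgroups of $\Aut(F_n)$.

\begin{cor}
Let $E$ be a countable group with a normal subgroup isomorphic to $F_n$, where $2\le n<\infty$. Then $E$ is biexact if and only if every non-abelian free subgroup of $E$ has finite centralizer. If $E$ is torsion-free, this holds if and only if $E$ does not contain $\Z\times F_2$.
\end{cor}

\begin{proof}
The condition is necessary, by the last paragraph of the proof of Theorem~\ref{thm:A}. If it holds, the conjugation homomorphism $E\to\Aut(F_n)$ has finite kernel. Suppose that its image contains $\Z\times F_2$, and lift the generators to $z,a,b\in E$. Conjugation by $z$ preserves the finite cosets of the kernel that contain $a$ and $b$. So a non-trivial power of $z$ centralizes the free group $\langle a,b\rangle$, which is excluded. The image is thus biexact by Theorem~\ref{thm:B}. The group $E$ is measure equivalent to this image, so it is biexact by \cite{Sa}.
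\end{proof}

Theorem~\ref{thm:A} and \cite[Theorem~15.1.5]{BO} give the following.

\begin{cor}
Let $H\le\Out(F_N)$, and let $\mathcal A\subseteq\mathcal L(H)$ be a diffuse von Neumann subalgebra with non-amenable relative commutant. Then there is a free subgroup $Q\le H$ of rank two such that a corner of $\mathcal A$ embeds into $\mathcal L(C_H(Q))$ inside $\mathcal L(H)$, in the sense of Popa.
\end{cor}

Finally, Sako~\cite{Sa} proved that biexactness is invariant under measure equivalence. Together with Theorem~\ref{thm:B}, this yields:

\begin{cor}
Let $H\le\Out(F_N)$ and $H'\le\Out(F_{N'})$ be measure equivalent. Then $H$ contains $\Z\times F_2$ if and only if $H'$ does.
\end{cor}

\end{document}
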